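\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Lem}{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newcommand{\Oh}{\hat O}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\sep}{\operatorname{sep}}

\title{Almost Linear Exact Distance Oracles with Constant Query Time for Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that exact distances in an $n$-vertex planar graph can be reported in constant time from a data structure of size $O(n^{1+\varepsilon})$, for every fixed $\varepsilon>0$. The graph may be directed and may have arbitrary nonnegative lengths. The worst-case query time is $2^{O(1/\varepsilon)}$. The smallest previous oracle with constant query time has size $O(n^{3/2+\varepsilon})$ and applies only to undirected unweighted planar graphs.
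\end{abstract}

\section{Introduction}

An \emph{exact distance oracle} for a graph is a data structure that, given two vertices $s$ and $t$, returns the length of a shortest path from $s$ to $t$. A table of size $n^2$ does this in constant time. For planar graphs one hopes to keep the constant query time with space close to linear.

Much is known if queries may be slower. Building on Cabello's use of Voronoi diagrams~\cite{Cab}, Cohen-Addad, Dahlgaard and Wulff-Nilsen~\cite{CDW} obtained $O(n^{5/3})$ space with $O(\log n)$ query time. Gawrychowski et al.~\cite{GMWW} reduced the space to $O(n^{3/2})$. Charalampopoulos et al.~\cite{CGMW} reached $O(n^{1+\varepsilon})$ space with polylogarithmic query time, and Long and Pettie~\cite{LoP} reached $n^{1+o(1)}$ space with $\log^{2+o(1)}n$ query time. The latter bounds can now be attained with $n^{1+o(1)}$ preprocessing time~\cite{MP}. All these oracles handle weighted directed graphs.

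For constant query time, the first truly subquadratic bound is due to Fredslund-Hansen, Mozes and Wulff-Nilsen~\cite{FMWN}. Their oracle, for undirected unweighted planar graphs, has size $O(n^{5/3+\varepsilon})$ and query time $O(\log(1/\varepsilon))$. It rests on Li and Parter's bound on the number of distance patterns along a face~\cite{LiP}. Fredslund-Hansen, Mozes and Weimann~\cite{FMW} recently improved that bound, which lowers the size to $O(n^{3/2+\varepsilon})$. Their bound on the number of patterns is tight. This leaves open whether constant query time is possible with smaller space. For weighted planar graphs we know of no earlier truly subquadratic oracle with constant query time.

\paragraph{Our results and techniques.}
We bring the exponent arbitrarily close to $1$, and we allow both weights and directions.

\begin{Thm}\label{thm:main}
Let $G$ be a directed $n$-vertex planar graph with nonnegative lengths. For every fixed $0<\varepsilon\le1$, $G$ has an exact distance oracle of size $O(n^{1+\varepsilon})$ with worst-case query time $2^{O(1/\varepsilon)}$.
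\end{Thm}

The single choice $\varepsilon=1/4$ already improves on the entire tradeoffs of~\cite{FMWN,FMW}. Queries are deterministic. Like the main theorem of~\cite{FMWN}, Theorem~\ref{thm:main} concerns space and query time, and we claim no bound on the preprocessing time.

The outer layer of the oracle is familiar. As in~\cite{CGMW,LoP}, a query climbs a recursive $r$-division, using point location to find a boundary vertex on the shortest path at each level. As in the edit distance oracle of~\cite{Edit}, we settle for a constant number of candidate vertices and try them all. The obstacle to constant time is point location itself, which since~\cite{GMWW} has been a binary search that tests the query vertex against $O(1)$ shortest paths per step. We show how to test it against $n^{\delta}$ shortest paths in one step. There are three ingredients.

\begin{enumerate}
\item \emph{Patterns of digits} (Section~\ref{sec:patterns}). In a disk, the position of a point relative to all shortest paths from one boundary vertex to later ones is described by an integer. We take such integers for many boundary vertices and look at one digit of each. The resulting vector takes few values, whatever the lengths are, so it can index a table. Counting patterns by VC-dimension and tabulating over them comes from~\cite{LiP,FMWN}, where patterns are differences of distances. Searching by digits is in the spirit of Chan and P\u{a}tra\c{s}cu~\cite{CP}.

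\item \emph{Disjoint paths in a disk} (Section~\ref{sec:disk}). Patterns let us search among nested paths. We store them compactly using the structure of multiple-source shortest paths~\cite{Klein,DKPW}. Arbitrary disjoint paths reduce to nested ones by a sampling argument modeled on the Delaunay hierarchy~\cite{Dev}.

\item \emph{Cuts that shortest paths rarely cross} (Section~\ref{sec:skeletons}). To reduce the whole graph to disks, we decompose it along curves that the stored paths cross few times on average. Shortest path separators do not give this, since two directed shortest paths can cross many times. We use random balls instead, as in~\cite{CKR,BNW}. Decompositions of small width also appear in recent work on directed disjoint shortest paths~\cite{CQW}.
\end{enumerate}

\section{Preliminaries}

We use a word RAM with $\Omega(\log n)$-bit words, in which a sum of lengths fits in $O(1)$ words. Space is counted in words, and $n$ is assumed to be large.

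We may assume that $G=(V,E)$ is a simple plane triangulation in which every edge carries two opposite arcs. Missing arcs are given a length exceeding the sum of all original lengths, and an answer that large is read as $\infty$. We perturb the lengths infinitesimally, so that they are positive and distinct paths have distinct lengths. The perturbation serves only to select shortest paths; stored distances are unperturbed. We write $d(u,v)$ for the distance from $u$ to $v$. Connectivity, cuts and faces refer to underlying undirected graphs.

\paragraph{Parameters and tries.}
Fix $\delta$ with $1/\log n\le\delta\le1$. Let $b$ be the least power of two with $b\ge n^\delta$, and let $L=\lceil2/\delta\rceil$. Thus $b^L\ge n^2$ and $L=O(\log n)$. We write $\Oh(f)$ for $O(f\cdot(b\log n)^c)$, where $c$ is an absolute constant.

The \emph{canonical intervals} are obtained by splitting the integer interval $[0,b^L)$ recursively into $b$ equal children. A trie on these intervals stores $m$ integers in $\Oh(m)$ space and answers membership, rank and predecessor queries in $O(L)$ time.

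\paragraph{Regions and holes.}
Draw $G$ and its dual $G^*$ on the sphere. For every vertex $v$ fix a point $p_v$ that lies inside the dual face of $v$ and not on $G$. The triangle of $G$ containing $p_v$ has $v$ as a corner.

A \emph{region} is a nonempty set $W\subseteq V$ such that $G[W]$ is connected. Its \emph{holes} are the components of $G-W$, and $\cut(W)$ is the set of edges with exactly one end in $W$. A \emph{bond} is a region with exactly one hole. The cut of a bond is dual to a simple cycle of $G^*$.

Every hole $h$ of a region $W$ is a bond; let $C_h$ be its cycle. The cycles of two holes of $W$ are disjoint, because a common dual vertex would be a triangle with a corner in each hole. Hence the union $\Sigma_W$ of the closed dual faces of the vertices of $W$ is a sphere with one open disk removed per hole, and these disks have disjoint closures.

\paragraph{Decompositions of planar graphs.}
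We use two kinds of decomposition.

\begin{Lem}[$r$-division~\cite{Fre,KMS}]\label{lem:rdiv}
For $2\le r\le N$, the edges of an $N$-vertex simple planar graph can be partitioned into $O(N/r)$ pieces, each with at most $r$ vertices, of which $O(\sqrt r)$ are shared with other pieces.
\end{Lem}

A \emph{carving} of $G$ is a tree with leaf set $V$ whose internal nodes have degree three. Each tree edge splits $V$ into two \emph{sides}. Given edge weights, the \emph{width} of the carving is the largest weight of the cut of a side.

\begin{Lem}[Bond carvings~{\cite[(5.1)]{ST}}]\label{lem:bond}
A $2$-connected graph with nonnegative integer edge weights has a carving of minimum width in which every side induces a connected subgraph.
\end{Lem}

\paragraph{Planar supports.}
A family $\mathcal F$ of vertex sets of a graph is \emph{non-piercing} if, for all $F,F'\in\mathcal F$, both $F$ and $F\setminus F'$ induce connected subgraphs. The empty set counts as connected. Raman and Singh show that non-piercing families in planar graphs are what they call cross-free, and that cross-free families have supports. This gives the following combinatorial form of a theorem of Raman and Ray~\cite{RR}.

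\begin{Lem}[Planar support~\cite{RS}]\label{lem:support}
Let $\mathcal F$ be a non-piercing family in a connected planar graph. For every vertex set $Y$ there is a planar graph on $Y$ in which $F\cap Y$ induces a connected subgraph for every $F\in\mathcal F$.
\end{Lem}

\section{Patterns}\label{sec:patterns}

A \emph{port graph} is a connected plane graph $H$ of size $O(n)$, drawn in a closed disk, that meets the boundary of the disk only in $k\ge2$ vertices of degree one, its \emph{ports}. Every edge carries two arcs of positive length, and shortest paths are unique. We send a boundary point other than a port to infinity, so that the disk becomes the upper half-plane and the ports are $0,\dots,k-1$ on the axis. In this section and the next, a \emph{point} is a point of the open upper half-plane that is not on $H$.

\begin{Def}[Chord and petal]
For ports $s<t$, the \emph{chord} $P(s,t)$ is the shortest path in $H$ from $s$ to $t$. Its \emph{petal} $S(s,t)$ is the open set enclosed by $P(s,t)$ and the segment $[s,t]$.
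\end{Def}

\begin{Lem}\label{lem:petals}
(a) If $[s,t]\subseteq[s',t']$, then every point of $S(s,t)$ is in $S(s',t')$.

(b) For every finite set $Y$ of points there is a simple planar graph $\Gamma(Y)$ on $Y$ in which $S\cap Y$ induces a connected subgraph for every petal $S$.
\end{Lem}
\begin{proof}
Add to $H$ the segments between consecutive ports and, for all ports $s<t$, the lower semicircle with diameter $[s,t]$. Turn crossings into vertices, and call the resulting plane graph $H^+$. We regard faces of $H^+$ as vertices of its dual.

Let $P=P(s,t)$ and $P'=P(s',t')$ be any two chords, with petals $S$ and $S'$. Let $C$ be a connected component of the set of faces that lie in $S$ but not in $S'$. We claim that $C$ borders a segment of the axis.

Orient the edges on the boundary of $C$ so that $C$ is on their right. At every vertex the in-degree equals the out-degree, so these arcs contain a simple directed cycle. The face to the left of such an arc is outside $S$ or inside $S'$. Suppose the claim fails. Since a petal lies to the right of its chord, each arc of the cycle can be assigned one of two types:
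\begin{enumerate}
\item[(i)] an arc of $P$, which is not an arc of $P'$ because its right face is outside $S'$;
\item[(ii)] the reverse of an arc of $P'$.
\end{enumerate}
Both types occur, as $P$ and $P'$ are simple. A maximal run of type (i) is a subpath of $P$ from a vertex $y$ of $P'$ to another vertex $z$ of $P'$. If $y$ preceded $z$ on $P'$, uniqueness of shortest paths would make the run a subpath of $P'$. So the run leads to an earlier vertex of $P'$. So does every arc of type (ii). This is impossible on a cycle, and the claim follows.

The segment bordered by $C$ is contained in $[s,t]$ and not in $[s',t']$. In case (a) there is no such segment, so there is no component $C$. This proves (a).

For (b), let $F(s,t)$ be the set of faces enclosed by $P(s,t)$ and the semicircle on $[s,t]$. It is the interior of a simple cycle, hence connected. The part of $F(s,t)\setminus F(s',t')$ below the axis is a difference of two half-disks centered on the axis, hence connected. By the claim, every component of the part above the axis is adjacent to the part below. So the sets $F(s,t)$ are non-piercing. Apply Lemma~\ref{lem:support} to the faces that contain points of $Y$. Represent each such face by one of its points, and attach its other points to that one as leaves.
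\end{proof}

For a point $x$ and a port $s$, let $g_x(s)$ be the least port $t>s$ with $x\in S(s,t)$, or $k$ if there is none. By Lemma~\ref{lem:petals}(a), $g_x$ is nondecreasing, and for ports $s<t$,
\begin{equation}\label{eq:g}
x\in S(s,t)\iff g_x(s)\le t.
\end{equation}

\begin{Def}[Pattern]
Let $\sigma=(\sigma_1<\dots<\sigma_q)$ be a sequence of ports with $1\le q\le b$, and let $J$ be a non-singleton canonical interval. The \emph{pattern} of a point $x$ with respect to $(\sigma,J)$ records, for each $i$, whether $g_x(\sigma_i)$ is below $J$, above $J$ or in $J$, and in the last case which child of $J$ contains it.
\end{Def}

\paragraph{Bounding the number of patterns.}
Although a pattern may have $b$ entries, only polynomially many patterns occur.

\begin{Cor}\label{cor:count}
There are $O(b^{18})$ distinct patterns with respect to any $(\sigma,J)$.
\end{Cor}
\begin{proof}
Suppose that for some ten petals, all $2^{10}$ membership vectors are realized by points. Index these petals by the pairs from $\{1,\dots,5\}$, and choose a point $x_i$ that lies in exactly those whose index contains $i$. Then $\Gamma(\{x_1,\dots,x_5\})$ is $K_5$, contradicting its planarity. By the Sauer--Shelah lemma~\cite{Sauer}, any $z$ petals therefore admit $O(z^9)$ membership vectors. By~\eqref{eq:g}, the pattern is determined by membership in at most $b(b+1)$ fixed petals.
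\end{proof}

This lets us perform $b$ comparisons at once.

\begin{Lem}[Simultaneous comparison]\label{lem:compare}
Fix $\sigma$. One can assign a record of size $\Oh(1)$ to every point $x$, and to every sequence $\theta_1\ge\dots\ge\theta_q$ of integers in $[0,k]$, so that the number of indices $i$ with $g_x(\sigma_i)\le\theta_i$ can be computed from the two records in $O(L)$ time.
\end{Lem}
\begin{proof}
Write $y_i=g_x(\sigma_i)$. For each $J$, number the patterns with respect to $(\sigma,J)$ consecutively; the numbering itself is not stored. The record of $x$ is the trie of the at most $bL$ non-singleton canonical intervals that contain some $y_i$. Each node $J$ holds the number of the pattern of $x$. The record of $\theta$ is the corresponding trie for the $\theta_i$. Each of its nodes holds a table indexed by pattern numbers, which has size $\Oh(1)$ by Corollary~\ref{cor:count}.

The query descends both tries from the root. It maintains that, for some index $i$, both $y_i$ and $\theta_i$ lie in the current interval $J$. If a non-singleton child of $J$ has this property too, the table entry names such a child and we move to it. Whether a child has the property depends only on $\theta$ and the pattern.

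Suppose no such child exists. For $j\le i$ we have $y_j\le\max J$ and $\theta_j\ge\min J$. For $j\ge i$ we have $y_j\ge\min J$ and $\theta_j\le\max J$. So $y_j$ and $\theta_j$ are never both below $J$ or both above $J$. If they lie in the same child, that child is a singleton and they are equal. Thus $\theta$ and the pattern determine every comparison, and the table entry holds the answer.
\end{proof}

\section{Point location among disjoint chords}\label{sec:disk}

Fix a port graph $H$ and a set $X$ of points, and let $N=|E(H)|+|X|=O(n)$. We will store many families of chords. We therefore distinguish \emph{shared} space, which is paid once for $H$ and $X$, from the space paid per family.

A \emph{chain} is a family of chords $P(s_i,t_i)$ with $s_1<\dots<s_m<t_m<\dots<t_1$. By Lemma~\ref{lem:petals}(a), the petals of a chain that contain a given point form a prefix of the chain.

\begin{Lem}\label{lem:chain}
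With $\Oh(N)$ shared space and $\Oh(m)$ space per chain of $m$ chords, the number of petals of a chain that contain a given $x\in X$ can be found in $O(L^2)$ time.
\end{Lem}
\begin{proof}
Let $T_s$ be the shortest path tree of $H$ out of port $s$. For a canonical interval $I$ containing a port, let $U_I=\bigcup_{s\in I}T_s$. The \emph{cells} of $I$ are the components of the open upper half-plane minus $U_I$. For $s\in I$, the value $g_x(s)$ depends only on the cell of $x$. Every cell of $I$ is contained in one cell of each child of $I$ that contains a port.

A cell is \emph{inner} if it is a bounded face of $U_I$. Any other cell is \emph{outer}, and borders the gap following some port $j$ on the axis. Here the gap following $k-1$ passes through infinity. We represent an outer cell by $j$. For $s\in I$, its points lie in $S(s,t)$ exactly when $s\le j<t$.

\emph{Counting inner cells.} The ports $s$ for which $T_s$ contains a given arc $yz$ form a cyclic interval~\cite{Klein}. Indeed, the shortest paths from all ports to $z$ form a tree. The ports in question are those separated from $z$ by deleting the edge $yz$ from this tree, and the ports of two disjoint connected subgraphs cannot interleave. So each arc lies in $T_s\setminus T_{s-1}$ for at most one $s$. The number of inner cells of $I$ is $|E(U_I)|-|V(H)|+1$, which is at most the sum of $|T_s\setminus T_{s-1}|$ over consecutive ports $s-1,s\in I$. Hence the intervals of one level have $O(N)$ inner cells in total.

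\emph{Preprocessing.} Let $\sigma(I)$ list the first port of each child of $I$ that contains a port. For each $x\in X$ we store its cell for the root interval. For each inner cell of a non-singleton $I$, we store the cell containing it in each of these children. We also store the record of one of its points with respect to $\sigma(I)$, from Lemma~\ref{lem:compare}. This is $\Oh(N)$ shared space.

Given a chain, let $\theta(s)=t_i$ for the least $i$ with $s_i\ge s$, and let $\theta(s)=0$ for $s>s_m$. This function is nonincreasing. We store tries for the $s_i$ and for the $t_i$. For each of the at most $mL$ non-singleton intervals $I$ containing some $s_i$, we store the record of the values of $\theta$ on $\sigma(I)$.

\emph{Query.} The condition $g_x(s)\le\theta(s)$ holds for a prefix of the ports. Let $s^*$ be the last port of this prefix, or $-1$ if it is empty. By~\eqref{eq:g}, the answer is $|\{i:s_i\le s^*\}|$. We descend from the root through the intervals $I$ containing $s^*$, keeping track of the cell of $x$. At $I$ we compute
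\[
\alpha=|\{i:s_i<\min I\}|\qquad\text{and}\qquad\beta=|\{i:s_i\le\max I\}|.
\]
The answer lies between $\alpha$ and $\beta$. We apply the first case that fits.
\begin{enumerate}
\item If $\alpha=\beta$ or $I$ is a singleton, return $\beta$.
\item If the cell is outer, represented by $j$, find the number $a$ of indices with $s_i\le j<t_i$. These indices form a prefix, so two rank queries suffice. For $\alpha<i\le\beta$, the $i$th petal contains $x$ exactly when $i\le a$. Return $\max(\alpha,\min(a,\beta))$.
\item Otherwise use Lemma~\ref{lem:compare} to count the ports of $\sigma(I)$ that are at most $s^*$. If there are none, which can happen only at the root, return $0$. If there are $c>0$, move to the $c$th child of $I$.
\end{enumerate}
There are $O(L)$ steps, each taking $O(L)$ time.
\end{proof}

A family of disjoint chords need not be a chain. The next lemma gives each point a short list of chains to consult, and the list does not depend on the family.

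\begin{Lem}\label{lem:guards}
There are sets $A(x)\subseteq X$ of size $O(L)$ for $x\in X$, and sets $M(S)\subseteq S\cap X$ of size $\Oh(1)$ for petals $S$, such that $A(x)\cap M(S)\ne\emptyset$ whenever $x\in S$.
\end{Lem}
\begin{proof}
It suffices to serve half of the points of any given $X'\subseteq X$. We then repeat on the remaining points, and let $M(S)$ be the union of the sets from all $O(\log n)$ rounds.

Let $X_0=X'$, and obtain $X_{j+1}$ by keeping each point of $X_j$ independently with probability $1/b$. With probability $1-o(1)$ we have $X_L=\emptyset$. Let $M(S)$ be the last nonempty set $S\cap X_j$, or $\emptyset$ if there is none. A set of more than $4b\ln n$ points vanishes in one step with probability at most $n^{-4}$. There are $O(n^2)$ petals, so with probability $1-o(1)$ all the sets $M(S)$ have size at most $4b\ln n$.

Fix a graph $\Gamma(Y)$ for each $Y\subseteq X'$. Let $A(x)$ consist of $x$ and its neighbors in the graphs $\Gamma(X_j\cup\{x\})$, for $0\le j<L$. Suppose $x\in S\cap X'$ and $M(S)=S\cap X_j$. Then $M(S)\cup\{x\}$ is connected in $\Gamma(X_j\cup\{x\})$. So $M(S)$ contains $x$ or a neighbor of $x$, as required.

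The set $X_j\cup\{x\}$ is independent of the event $x\in X_j$, which has probability $b^{-j}$. By planarity,
\[
\sum_{x\in X'}\mathbb E\big[\deg_{\Gamma(X_j\cup\{x\})}x\big]
=b^j\,\mathbb E\Big[\sum_{x\in X_j}\deg_{\Gamma(X_j)}x\Big]
\le 6b^j\,\mathbb E|X_j|=6|X'|.
\]
So with probability at least $1/2$, the sum of $|A(x)|-1$ over $X'$ is at most $12L|X'|$. In that case at least half of the points have $|A(x)|\le24L+1$. Fix an outcome in which all these events hold.
\end{proof}

\begin{Lem}\label{lem:disk}
With $\Oh(N)$ shared space and $\Oh(m)$ space per family of $m$ vertex-disjoint chords, one can compute for a given $x\in X$, in $O(L^3)$ time, a label in $\{0,\dots,m\}$ that determines which petals of the family contain $x$.
\end{Lem}
\begin{proof}
The intervals of two disjoint chords are nested or disjoint, and in the second case the petals are disjoint. So chords of the family whose petals share a point form a chain. The label is the index of the innermost petal containing $x$, or $0$ if there is none. By Lemma~\ref{lem:petals}(a), it determines all petals containing $x$.

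For $w\in X$, the chords whose petals $S$ satisfy $w\in M(S)$ form a chain. These chains have total length $\Oh(m)$. We store the nonempty ones by Lemma~\ref{lem:chain}, in a trie keyed by $w$. Every petal containing $x$ appears in the chain of some $w\in A(x)$. We query these $O(L)$ chains and return, among the petals found to contain $x$, the one with the shortest interval.
\end{proof}

\section{Point location among shortest paths}\label{sec:skeletons}

We now return to the whole graph $G$.

\begin{Def}[Skeleton]
A \emph{skeleton} is a union of $O(b)$ paths, each a single edge or a shortest path of $G$, such that no internal vertex of one path lies on another. The ends of the paths are its \emph{terminals}.
\end{Def}

\begin{Thm}\label{thm:locate}
For any family $\mathcal K$ of $n^{O(1)}$ skeletons there is a structure of size $\Oh(n+|\mathcal K|)$ that, given $K\in\mathcal K$ and $v\in V$, finds the face of $K$ containing $p_v$ in $O(L^3)$ time.
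\end{Thm}

We first treat a region that contains no terminal and that the skeleton enters few times. We then show how to find such regions.

\begin{Lem}\label{lem:region}
Let $W\ne V$ be a region with at most four holes, and let $N$ be the sum of the degrees of its vertices. With $\Oh(N)$ shared space, any skeleton $K$ with no terminal in $W$ and with $m\ge1$ edges in $\cut(W)$ can be stored in $\Oh(m^{20})$ space so that, given $v\in W$, the face of $K$ containing $p_v$ is found in $O(L^3)$ time.
\end{Lem}
\begin{proof}
Put a port where each edge of $\cut(W)$ crosses the boundary of $\Sigma_W$. Join it to its end in $W$ by the half-edge, with length $1$ in both directions. Then $K\cap\Sigma_W$ consists of $m/2$ disjoint directed paths between ports, which we call \emph{strands}. Apart from its two half-edges, a strand is a shortest path of $G$ contained in $G[W]$. So it is the unique shortest path between its ports within $\Sigma_W$.

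Fix a base point $o$ in the interior of $\Sigma_W$ and off $G$. For each $v\in W$ fix a curve $\gamma_v$ from $o$ to $p_v$ in the interior of $\Sigma_W$, in general position with respect to $G$. The \emph{signature} of $v$ lists, for each strand, the parity of its number of crossings with $\gamma_v$.

The signature determines the face of $K$ containing $p_v$. To see this, suppose $v$ and $v'$ have the same signature. The curve from $p_v$ through $o$ to $p_{v'}$ crosses each strand an even number of times. A cycle of $K$ meets $\Sigma_W$ in whole strands, since the vertices of $K$ in $W$ have degree two in $K$. So no cycle of $K$ separates $p_v$ from $p_{v'}$, and they lie in the same face.

We split the strands into at most $20$ groups. For each group we compute a label with $O(m)$ possible values that determines the part of the signature belonging to that group. A table indexed by the tuple of labels then gives the face.

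\emph{Strands from a hole $h$ to itself.} The graph $G[W]$ with the ports on $C_h$ is a port graph in the disk bounded by $C_h$ that contains $\Sigma_W$. We use it twice, once with a fixed numbering of the ports and once with the reverse numbering. Each of these strands is a chord in one of the two, which gives at most $8$ groups in all. The curve $\gamma_v$ crosses a chord an odd number of times exactly when the petal contains just one of $o$ and $p_v$. So the label of $p_v$ from Lemma~\ref{lem:disk} suffices.

\emph{Strands from $h$ to $h'\ne h$.} There are at most $12$ such groups. Let $H$ be $G[W]$ with the ports on $C_h$ and $C_{h'}$, drawn in the annulus between these cycles. The universal cover of the annulus is a horizontal strip, with a shift $\tau$ to the right. Fix a shortest path $Q$ in $H$ from a port on $C_h$ to a port $c$ on $C_{h'}$. Its lifts cut the strip into closed domains $D_j=\tau^jD_0$, $j\in\mathbb Z$.

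Let $P$ be a strand from $s$ to $t$, and let $P'$ be the shortest path in $H$ from $s$ to $c$. By uniqueness, $P'$ meets $Q$ exactly in a common suffix, so each lift of $P'$ lies in one domain. Likewise $P$ meets $P'$ exactly in a common prefix, so each lift of $P$ lies between two consecutive lifts of $P'$. Hence each lift of $P$ lies in two consecutive domains. It follows that at most four lifts of $P$ meet $D_0$, and that they lie in $D_{-2}\cup\dots\cup D_2$.

Draw the part of the lifted graph contained in these five domains in a longer rectangle of the strip. Make it connected by adding very long edges between non-port vertices, and break ties infinitesimally. Number the ports so that those over $C_h$ come first. This is a port graph of size $O(N)$ that does not depend on $K$. The lifts of strands that meet $D_0$ are disjoint chords of it, because a competing path either uses a very long edge or projects to a different, hence longer, walk with the same ends.

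Fix a lift $\hat o$ of $o$, and let $\hat p_v$ be the lift of $p_v$ in $D_0$. The lift of $\gamma_v$ starting at $\hat o$ ends at $\tau^{j_v}\hat p_v$ for some integer $j_v$. The label of $v$ consists of $j_v\bmod2$, kept in shared space, and the label of $\hat p_v$ from Lemma~\ref{lem:disk}.

To see that this suffices, index the lifts of $P$ from left to right, and let $\iota(z)$ be the index of the last lift to the left of $z$. The number of crossings of $\gamma_v$ with $P$ is congruent to $\iota(\hat p_v)+j_v-\iota(\hat o)$ modulo $2$. The label tells on which side $\hat p_v$ lies of each lift that meets $D_0$. Every other lift has all of $D_0$ on one side. So the label determines $\iota(\hat p_v)$, and with it the parity.
\end{proof}

\paragraph{Cuts with few crossings.}
Given a multiset of paths, the \emph{load} of an edge is the number of paths that use it. The load of a set of edges is the sum of their loads.

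\begin{Lem}\label{lem:cut}
Given a multiset of $m$ shortest paths of $G$ and a set $M\subseteq V$, one can partition $V$ into three bonds, each of which contains at most $\max(1,|M|/2)$ vertices of $M$ and has a cut of load $O(m\log^2n)$.
\end{Lem}
\begin{proof}
We first show that any set $U$ of $N\ge2$ vertices splits into two parts of size at most $7N/8$, with load $O(m\log n)$ between them.

Let $B^+(x,r)=\{v:d(x,v)\le r\}$ and $B^-(x,r)=\{v:d(v,x)\le r\}$. Let $\Delta$ be the least radius for which, for some $x\in U$, each of $B^+(x,\Delta)$ and $B^-(x,\Delta)$ contains more than $3N/4$ vertices of $U$. Then $\Delta>0$. Fix this $x$ and put
\[
U_\rho=U\cap B^+(x,\Delta+\rho)\cap B^-(x,\Delta+\rho).
\]
We have $|U_0|>N/2$. By minimality of $\Delta$, each $z\in U_0$ has a sign such that all its balls of that sign and of radius less than $\Delta$ contain at most $3N/4$ vertices of $U$. After reversing all arcs and paths if necessary, the sign is $+$ on a set $Z\subseteq U_0$ with $|Z|>N/4$.

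Choose $\rho$ uniformly from $(0,\Delta)$ and, independently, a random order $z_1,z_2,\dots$ of $Z$. Let $A_i=\bigcup_{j\le i}B^+(z_j,\rho)$. Take the first $i$ with $|A_i\cap U_\rho|\ge N/8$, which exists since $Z\subseteq U_\rho$. Then $U'=A_i\cap U_\rho$ has between $N/8$ and $7N/8$ vertices. Every edge between $U'$ and $U\setminus U'$ has an end in $U_\Delta$, and lies in the cut of $A_i$, of $B^+(x,\Delta+\rho)$ or of $B^-(x,\Delta+\rho)$.

Consider an arc $yy'$ of length $\lambda$. By the triangle inequality, it leaves $B^+(x,\Delta+\rho)$ with probability at most $\lambda/\Delta$. The same bound holds for entering $B^-(x,\Delta+\rho)$. For $A_i$ we argue as in~\cite{CKR}. If the arc leaves $A_i$, then the first center $z$ whose ball contains $y$ satisfies $d(z,y)\le\rho<d(z,y)+\lambda$. Rank the centers by their distance to $y$. For the center of rank $j$ to play this role, it must also precede the $j-1$ centers of smaller rank in the random order. So the arc leaves $A_i$ with probability at most $\sum_j\lambda/(j\Delta)=O(\lambda\log n/\Delta)$.

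On any of the given paths, the subpath from the first to the last vertex in $U_\Delta$ has length at most $4\Delta$, as the route through $x$ shows. This subpath contains all but at most two of the edges of the path with an end in $U_\Delta$. Entries to a set and exits from it alternate along a path. Hence the path has $O(\log n)$ edges between $U'$ and $U\setminus U'$ in expectation, and some outcome gives the desired split.

Splitting $V$ recursively gives a binary tree of depth $O(\log n)$. Every edge leaving one of its sets is cut by the split of an ancestor. Suppressing the root therefore gives a carving of width $O(m\log^2n)$, with loads as weights. By Lemma~\ref{lem:bond}, there is such a carving whose sides are bonds. Take an internal node that is a centroid for the leaves in $M$, or any internal node if $|M|\le1$. Its three branches form the partition.
\end{proof}

We now prove Theorem~\ref{thm:locate}.

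\paragraph{The decomposition.}
We build a tree of regions with root $V$, each with at most four holes. Let $W$ be a region of the tree with $|W|\ge2$, and let $\mathcal K(W)$ be the set of skeletons with a terminal in $W$. Apply Lemma~\ref{lem:cut} twice to the $O(b|\mathcal K(W)|)$ shortest paths of these skeletons: once with $M=W$, and once with $M$ containing one vertex from each hole of $W$. We call the cuts of the six resulting bonds the \emph{splitting cuts} of $W$. The children of $W$ are the components of the graphs $G[W\cap Y\cap Y']$, where $Y$ is a bond of the first partition and $Y'$ is a bond of the second.

Every edge between two children lies in a splitting cut. Each child has at most $|W|/2$ vertices, so the depth is at most $\log_2n$. The complement of $W\cap Y\cap Y'$ is the union of the connected sets $V\setminus Y$ and $V\setminus Y'$ and the holes of $W$. All but at most two of these holes meet $V\setminus Y'$, so this complement has at most four components. Every component of $G[W\cap Y\cap Y']$ is adjacent to this complement. Hence each child again has at most four holes.

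Call a region of the tree \emph{active} for $K$ if it contains a terminal of $K$. There are $O(b\log n)$ such regions. The \emph{cost} of $K$ is the number of its edges in a splitting cut, summed over all splitting cuts of its active regions. The sum of all costs is
\[
\sum_W O\big(b\,|\mathcal K(W)|\log^2n\big)=O\big(|\mathcal K|\,b^2\log^3n\big).
\]
So at least half of the skeletons have cost $\Oh(1)$. We assign these to the present tree and repeat the construction for the others. After $O(\log n)$ trees, every skeleton has cost $\Oh(1)$ in its own tree.

\paragraph{Preprocessing.}
In each tree, number the vertices in leaf order, so that regions are intervals. Number the edges of each splitting cut along its dual cycle. We store the following.
\begin{enumerate}
\item For each vertex, its number and the array of regions containing it.
\item For each region $W'$ with parent $W$, the shared part of Lemma~\ref{lem:region}. We also choose an edge $e(W')$ from $W'$ to $W\setminus W'$, which exists since $G[W]$ is connected. We store the name of a splitting cut of $W$ containing this edge, and its position there.
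\item For each skeleton $K$, a trie on the endpoints of its active regions, with the smallest active region covering each resulting range. For each terminal we store the answer itself.
\item For each $K$ and each splitting cut of an active region, a trie on the positions of the edges of $K$ in the cut. These edges divide the dual cycle into open arcs, or leave it whole. For each part we store the face of $K$ containing it.
\item For each $K$ and each inactive child $W'$ of an active region such that $K$ has a vertex in $W'$, the structure of Lemma~\ref{lem:region}. These are kept in a trie keyed by $W'$.
\end{enumerate}

\paragraph{Space analysis.}
Regions of equal depth are disjoint, so items 1 and 2 take $\Oh(n)$ space. Items 3 and 4 take $\Oh(1)$ space per skeleton. For a fixed $K$, the regions $W'$ in item 5 are pairwise disjoint, and each has an edge of $K$ in its cut. Any edge of $\cut(W')$ lies in a splitting cut of a proper ancestor of $W'$, and that ancestor is active. So the values $m$ in Lemma~\ref{lem:region} sum to at most twice the cost of $K$. Thus item 5 also takes $\Oh(1)$ space per skeleton.

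\paragraph{Query.}
Use item 3 to find the smallest active region $W$ containing $v$. If $W=\{v\}$, the answer is stored. Otherwise let $W'$ be the child of $W$ containing $v$. If $W'$ appears in item 5, apply Lemma~\ref{lem:region}. If it does not, the connected set $\Sigma_{W'}$ is disjoint from $K$. Then $p_v$ is in the same face of $K$ as the point where $e(W')$ crosses its dual edge, and a predecessor query in item 4 gives this face. The time is $O(L^3)$. This proves Theorem~\ref{thm:locate}.

\section{$O(n^{1+\varepsilon})$ space distance oracle}

Let $T$ be the shortest path tree out of a vertex $u$, or into $u$, and let $B\subseteq V\setminus\{u\}$ be nonempty. The \emph{color} of a vertex $v$ is its nearest ancestor in $T$ that belongs to $B\cup\{u\}$, possibly $v$ itself. The color classes play the role of Voronoi cells.

\begin{Lem}[Candidates]\label{lem:candidates}
There are $O(|B|)$ skeletons and a structure of size $\Oh(|B|)$ such that, for any $v$, locating $p_v$ in $O(L)$ of these skeletons leads to a stored list of at most three colors that includes the color of $v$.
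\end{Lem}
\begin{proof}
The duals of the edges outside $T$ form a spanning tree $T^*$ of $G^*$, of maximum degree three. Mark the two triangles incident to the parent edge of each vertex of $B$. Also mark the branching nodes of the minimal subtree of $T^*$ that connects these triangles. Let $F$ be the set of the $O(|B|)$ edges of $T^*$ incident to marked nodes.

We claim that the corners of the triangles in any component of $T^*-F$ have at most three colors. This is clear for a marked triangle. Any other component is incident to at most two edges of $F$, since otherwise it would contain a branching node. Its triangles, glued along the component, form a polygon whose boundary walk visits all their corners. At most two edges of this walk are outside $T$. The others are edges of $T$ on unmarked triangles, so each joins two vertices of the same color. The walk therefore sees at most two colors. We store the colors of each component. It remains to find the component of the triangle containing $p_v$.

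Contract the components to obtain a tree with edge set $F$ and maximum degree three. Any such tree with $N\ge2$ nodes can be split into subtrees of at most $\max(1,N/b)$ nodes by removing a set $F'$ of $O(b)$ edges. Applying this recursively gives a search tree of depth $O(L)$ with at most $|F|$ internal nodes.

For an internal node with removed set $F'$, let $K$ consist of the primal edges of $F'$ and the paths in $T$ between their ends and $u$. Cutting these paths at $u$, at those ends and at branching vertices shows that $K$ is a skeleton. By Euler's formula $K$ has $|F'|+1$ faces. The forest $T^*-F'$ spans all triangles, does not cross $K$, and has $|F'|+1$ components. So each face of $K$ contains exactly one of these components. The face containing $p_v$ therefore tells us which child of the search node to visit.
\end{proof}

\paragraph{Preprocessing.}
Let $\ell\le L$ be the least integer with $b^\ell\ge n$. We build a recursive division in which a piece of height $i$ has at most $b^i$ vertices. The root is $G$, of height $\ell$. A piece of height $i\ge2$ is divided into $O(b)$ children by Lemma~\ref{lem:rdiv} with $r=b^{i-1}$. If it is already that small, it has one child, equal to itself.

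For a piece $R$, let $\partial R$ be the set of its vertices that are incident to an edge of $G$ outside $R$. Let $\sep(R)$ be the set of vertices shared by at least two children of $R$, or all vertices of $R$ if it has height $1$. The \emph{home} $R(u)$ of a vertex $u$ is the lowest piece containing all edges incident to $u$. Thus $u\in\sep(R(u))$ and $u\notin\partial R(u)$. We store the following.
\begin{enumerate}
\item For each piece $R$, the distances in $G$ between all vertices of $\sep(R)$. Each vertex $u$ stores its home and its index in the table of its home.
\item For each $u$ with $\partial R(u)\ne\emptyset$, the structures of Lemma~\ref{lem:candidates} for the trees out of $u$ and into $u$, with $B=\partial R(u)$. With each listed color $c$ we store $d(u,c)$ and $d(c,u)$.
\item One structure of Theorem~\ref{thm:locate} for all the $O(n^2)$ skeletons of item 2.
\end{enumerate}

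\paragraph{Space analysis.}
There are at most $2^{O(L)}b^{\ell-i}$ pieces of height $i$. Such a piece has $|\sep(R)|=O(b^{(i+1)/2})$, even if each vertex is counted once for every child containing it. A boundary vertex of a child of $R$ is either in $\sep(R)$, or it is in $\partial R$ and belongs to just one child. Summing over the heights above $i$ gives
\[
\sum_{R\text{ of height }i}|\partial R|\le\sum_{j>i}2^{O(L)}b^{\ell-j}b^{(j+1)/2}\le2^{O(L)}b^{\ell-i/2}.
\]
At most $|\sep(R)|$ vertices have home $R$. So the number of skeletons plus the size of item 1 is, up to a constant factor, at most
\[
\sum_R|\sep(R)|\big(|\sep(R)|+|\partial R|\big)\le2^{O(L)}b^{\ell+1}\le2^{O(L)}nb^2.
\]
By Lemma~\ref{lem:candidates} and Theorem~\ref{thm:locate}, the total space is $2^{O(L)}\Oh(n)$.

\paragraph{Query.}
The procedure $\textsc{Query}(s,t)$ has three cases.
\begin{enumerate}
\item If $R(s)=R(t)$, return the distance stored in item 1.
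\item Otherwise, if $R(s)$ is no higher than $R(t)$, obtain the candidates for the color of $t$ in the tree out of $s$. Return the minimum of $d(s,c)+\textsc{Query}(c,t)$ over the candidates $c\ne s$.
\item Otherwise obtain the candidates for the color of $s$ in the tree into $t$. Return the minimum of $\textsc{Query}(s,c)+d(c,t)$ over the candidates $c\ne t$.
\end{enumerate}

Consider case 2 and write $R=R(s)$; case 3 is symmetric. Some edge incident to $t$ is outside $R$, since otherwise $R(t)$ would be $R$ or a lower piece. On the shortest path from $s$ to $t$, the first vertex incident to an edge outside $R$ belongs to $\partial R$. So the color of $t$ is a vertex of $\partial R$ on this path, and this candidate yields $d(s,t)$. By the triangle inequality, no candidate yields less.

The home of any $c\in\partial R$ contains an edge of $R$ and an edge outside $R$, so it is a proper ancestor of $R$. Each recursive call therefore increases the sum of the heights of the two homes. Correctness follows by induction, and the recursion has depth at most $2L$. A call spends $O(L^4)$ time on point location and makes at most three further calls. The query time is $O(3^{2L}L^4)=2^{O(L)}$.

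\paragraph{Choosing parameters.}
For an absolute constant $c\ge1$, the space is at most
\[
2^{O(1/\delta)}\,n^{1+c\delta}\log^cn,
\]
and the query time is $2^{O(1/\delta)}$. Taking $\delta=\varepsilon/(2c)$ proves Theorem~\ref{thm:main}.

These bounds also hold when $\delta$ depends on $n$. Let $q(n)\le\log n$ be any function tending to infinity, and let $1/\delta$ be a sufficiently small constant times $\log q(n)$. The oracle then has size $n^{1+o(1)}$ and query time $O(q(n))$, for example $O(\log^*n)$. For size $n^{1+o(1)}$, the best previous query time was $\log^{2+o(1)}n$~\cite{LoP,MP}.

\end{document}
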